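# Schäffer's diameter problem beyond separable spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Johnson and Odell proved that the isomorphism class of a separable infinite-dimensional Banach space has infinite Banach–Mazur diameter. We extend this, in ZFC, to every space whose density is a strong limit cardinal. We also show that it can fail at the next cardinal. Under $\diamondsuit$ there is a nonseparable subspace of $\ell_\infty$ whose isomorphism class has diameter at most $9$. Unless $0^\#$ exists, there is a space of density $\beth_\omega^+$ with the same bound.

## 1. Results

All spaces are real. Let $D(X)$ be the supremum of the Banach–Mazur distances $d((X,N_1),(X,N_2))$ over all equivalent norms $N_1,N_2$ on $X$. Schäffer [S] asked whether $D(X)=\infty$ for every infinite-dimensional Banach space $X$.

**Previous results.**

- Johnson and Odell [JO] proved this for separable $X$. They also record a local argument covering the superreflexive and the classical spaces, cases checked by Gurarii.
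- Alspach and Sarı [AS] proved the conjecture of [JO] that separable infinite-dimensional elastic spaces contain $C[0,1]$.
- Godefroy [G] proved $D(X)=\infty$ for subspaces of $\ell_\infty$ containing an uncountable $\omega$-independent set. Under Martin's Maximum he obtained it for all infinite-dimensional subspaces of $\ell_\infty$.

The general problem is recorded as open in August 2026 in [FNY, footnote 2].

**New results.** An infinite cardinal $\kappa$ is a *strong limit* if $2^\mu<\kappa$ for all $\mu<\kappa$. These cardinals form a closed unbounded class whose first two members are $\aleph_0$ and $\beth_\omega$. The theorem of [JO] treats the first member, and Theorem A treats all the others.

**Theorem A (ZFC).** *Let $X$ be a nonseparable Banach space such that either*

1. *the density of $X$ is a strong limit cardinal, or*
2. *$X$ has a projectional resolution of the identity and a Markushevich basis (for example, $X$ is weakly compactly generated).*

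*Then for every $K$ there are equivalent norms $N_1,N_2$ such that $(X,N_1)$ does not $K$-embed into $(X,N_2)$. In particular, $D(X)=\infty$.*

**Theorem B.** *Suppose that either*

1. *$\lambda=\aleph_0$ and Jensen's $\diamondsuit$ holds, or*
2. *$\lambda$ is an uncountable strong limit cardinal of cofinality $\omega$, $2^\lambda=\lambda^+$, and $\square_\lambda$ holds.*

*Then there is a closed subspace $X\subseteq\ell_\infty(\lambda)$ of density $\lambda^+$ with $D(X)\le 9$.*

If $0^\#$ does not exist, Jensen's covering theorem gives $2^\lambda=\lambda^+$ and $\square_\lambda$ for every singular strong limit $\lambda$ (see [D]). Together with Godefroy's theorem, this yields the following.

**Corollary C.**

1. *ZFC proves that either Schäffer's problem has a negative answer or $0^\#$ exists. In particular, the answer is negative in $L$ and in all its set-forcing extensions.*
2. *If Martin's Maximum is consistent, Schäffer's problem for subspaces of $\ell_\infty$ is independent of ZFC.*

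I do not decide whether ZFC alone yields a counterexample.

**Borrowed ideas.** Like [JO], the proof of Theorem A plays a Lindenstrauss–Pełczyński renorming [LP] against a Maurey–Rosenthal coding [MR]. Theorem B uses guessing in the tradition of Ostaszewski, Kunen and Shelah (see [O], [Sh]). It also uses James's argument that $c_0$ is not distortable [J] and Pełczyński's absorption trick.

## 2. Proof of Theorem A

**Proposition 1.** *Let $\kappa$ be an uncountable cardinal and $X$ a closed subspace of a Banach space $Z$. Assume:*

- *(a) There are contractive projections $(P_\gamma)_{\gamma<\kappa}$ on $Z$ with $P_\gamma P_{\gamma'}=P_{\min(\gamma,\gamma')}$, $\operatorname{dens}P_\gamma X<\kappa$, and $P_\gamma x\to x$ for $x\in X$.*
- *(b) $X$ has a biorthogonal system $(x_t,f_t)$ of cardinality $\kappa$ with $\|x_t\|=1$ and $\sup\|f_t\|<\infty$.*

*Then the conclusion of Theorem A holds for $X$.*

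*Proof.* Fix $n$. Let $\mathcal S_n$ be the set of operators
$$\sum_{k=1}^n\pm(P_{\gamma_k'}-P_{\gamma_k}),\qquad \gamma_1\le\gamma_1'\le\gamma_2\le\dots\le\gamma_n'.$$
On $Z$ put $N_2(z)=\max\{\|z\|,\sup_{S\in\mathcal S_n}\|Sz\|\}$, so that $\|z\|\le N_2(z)\le2n\|z\|$. Two families of $n$ disjoint intervals have at most $2n$ nonempty intersections. Hence $\mathcal S_n\mathcal S_n\subseteq\mathcal S_n+\mathcal S_n$, and
$$N_2(Sz)\le2N_2(z)\qquad(S\in\mathcal S_n).\tag{1}$$

Index the biorthogonal system by pairs $(s,\alpha)$. Here $\alpha<\kappa$, and $s$ is a sequence of fewer than $n$ ordered pairs of distinct ordinals below $\kappa$. For a sequence $b=((\alpha_k,\beta_k))_{k=1}^n$ of such pairs, let $s_k$ consist of its first $k-1$ terms, and put
$$d_k^b=x_{s_k,\alpha_k}-x_{s_k,\beta_k},\qquad F_b=\sum_{k=1}^n f_{s_k,\alpha_k}.$$
Define the equivalent norm $N_1(x)=\max\{\|x\|/n,\sup_b|F_b(x)|\}$.

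We have $F_b(d^b_k)=1$. If $b'$ first differs from $b$ at place $j$, then $F_{b'}(d_k^b)$ equals $1$ for $k<j$, lies in $\{0,\pm1\}$ for $k=j$, and equals $0$ for $k>j$. Therefore
$$N_1\Big(\sum d_k^b\Big)\ge n,\qquad N_1\Big(\sum(-1)^kd_k^b\Big)\le2.\tag{2}$$

Suppose $T:X\to X$ is linear and $N_1(x)\le N_2(Tx)\le KN_1(x)$ for all $x$. Given $\varepsilon>0$, we choose $b$ and $0=\gamma_0<\dots<\gamma_n$ recursively.

At step $k$, the $\kappa$ vectors $P_{\gamma_{k-1}}Tx_{s_k,\alpha}$ lie in a space of density less than $\kappa$. So we can choose $\alpha_k\ne\beta_k$ such that $z_k=Td_k^b$ satisfies $\|P_{\gamma_{k-1}}z_k\|<\varepsilon$. Then choose $\gamma_k$ with $\|z_k-P_{\gamma_k}z_k\|<\varepsilon$.

The vectors $w_k=(P_{\gamma_k}-P_{\gamma_{k-1}})z_k$ satisfy $\sum N_2(z_k-w_k)\le4n^2\varepsilon$. An element of $\mathcal S_n$ maps $\sum(-1)^kw_k$ to $\sum w_k$. By (1) and (2),
$$n\le N_2\Big(\sum z_k\Big)\le4K+12n^2\varepsilon.$$
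Thus $K\ge n/4$. ∎

*Proof of Theorem A.* Let $\kappa=\operatorname{dens}X$. In case 2, condition (a) holds with $Z=X$. Condition (b) holds because every space with a Markushevich basis has a bounded one (Plichko; see [HM]).

Now let $\kappa$ be an uncountable strong limit. For $\gamma<\kappa$ write $\mu_\gamma=|\gamma|+\aleph_0$.

*Condition (a).* Enumerate a dense subset of $X$ in type $\kappa$, and let $X_\gamma$ be the closed span of its first $\gamma$ members. Well-order $B=B_{X^*}$. For $f\in B$, let $r_\gamma(f)$ be the least element of $B$ agreeing with $f$ on $X_\gamma$.

The least element of an equivalence class is also least in any subclass containing it. Hence $r_\gamma r_{\gamma'}=r_{\gamma'}r_\gamma=r_\gamma$ for $\gamma\le\gamma'$.

Embed $X$ canonically in $Z=\ell_\infty(B)$ and put $P_\gamma\varphi=\varphi\circ r_\gamma$. These are contractive projections with the required commutation rule. Since $P_\gamma$ fixes $X_\gamma$, we have $P_\gamma x\to x$ on $X$. Finally $|r_\gamma(B)|\le2^{\mu_\gamma}$, so $|P_\gamma Z|\le2^{2^{\mu_\gamma}}<\kappa$.

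*Condition (b).* Suppose $(x_\beta,f_\beta)_{\beta<\gamma}$ has been chosen. Let $Y$ be the closed span of these $x_\beta$, and choose at most $\mu_\gamma$ functionals in $B$ that $1$-norm $Y$. Since $|X|>2^{\mu_\gamma}$, some unit vector $x_\gamma$ is annihilated by these functionals and by all the earlier $f_\beta$. For $y\in Y$,
$$\|x_\gamma-y\|\ge\max(\|y\|,1-\|y\|)\ge\tfrac12.$$
So there is $f_\gamma\in Y^\perp$ with $f_\gamma(x_\gamma)=1$ and $\|f_\gamma\|\le2$. ∎

## 3. A criterion for finite diameter

The plan for Theorem B is to make every equivalent norm a multiple of the original one modulo a small subspace. The quotient will then absorb that subspace.

We work in $\ell_\infty(\Gamma)$, where $|\Gamma|=\lambda$ and $2^\lambda=\lambda^+$. (Recall that $\diamondsuit$ implies CH.) The symbol $\|\cdot\|$ denotes the supremum norm. Vectors are *disjoint*, written $u\perp v$, if their supports are disjoint. A *bounded sum* of disjoint unit vectors is a pointwise sum with bounded coefficients. It is the weak\* limit of its finite partial sums.

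### Frames

A *frame* $p$ consists of a linear subspace $E\subseteq \ell_\infty(\Gamma)$, not necessarily closed, disjoint nonempty index sets $I_1,I_2,\dots$, and pairwise disjoint unit vectors $y_i$ for $i\in\bigcup I_n$.

Let $Y^n$ be the space of bounded sums of $(y_i)_{i\in I_n}$. Let $V^m$ be the space of bounded sums over $\bigcup_{n\ge m}I_n$, and write $V=V^1$. We require that
$$Y^n\subseteq E\text{ for all }n,\qquad\text{and each }e\in E\text{ is disjoint from some }V^m.$$
The spaces $V^m$ are called *tails*. They are weak\* closed, and $E+V=E+V^m$.

A frame $q$ *extends* $p$ if $E_p\subseteq E_q\subseteq E_p+V_p$ and every tail of $p$ contains a tail of $q$. In that case $E_q+V_q\subseteq E_p+V_p$, so extension is transitive.

### Steps

Let $p$ be a frame, and let $\Lambda,I_1',I_2',\dots$ be disjoint nonempty sets. Put $I'=\bigcup I_n'$. Let $\pi$ map a subset of $\bigcup I_n$ onto $\Lambda\cup I'$ so that:

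- every fibre of $\pi$ meets all but finitely many $I_n$;
- $\pi^{-1}(I'_l)\subseteq\bigcup_{n\ge l}I_n$ for every $l$.

Define an isometric embedding $J:\ell_\infty(\Lambda\cup I')\to V$ by $Jc=\sum_{i\in\operatorname{dom}\pi}c_{\pi(i)}y_i$. Every $e\in E$ is disjoint from a tail, so
$$\|e+Jc\|\ge\|c\|\qquad(e\in E).\tag{3}$$

Let $Q\subseteq\ell_\infty(\Lambda)$ be a closed subspace with a dense linear subspace $Q^0$. Put
$$y_j'=J\mathbf 1_{\{j\}}\quad(j\in I'),\qquad E'=E+JQ^0+\sum_nY'^{\,n},$$
where the last sum is algebraic. Then $V'^{\,n}\subseteq V^n$ and $JQ^0\perp V'$. So these data form a frame $p'$ extending $p$, which we call a *$Q$-step* from $p$. It satisfies
$$E'+V'=E+J\big(Q^0\oplus\ell_\infty(I')\big).\tag{4}$$

### Towers

A *tower* is a sequence $(p_\alpha)_{\alpha<\lambda^+}$ of frames, each extending the earlier ones, such that $\operatorname{dens}E_\alpha\le\lambda$ and $p_{\alpha+1}$ is a $Q_\alpha$-step from $p_\alpha$. Put
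$$E_\infty=\bigcup_\alpha E_\alpha,\qquad X_\alpha=\overline{E_\alpha},\qquad X=\overline{E_\infty}.$$
By (3) the $X_\alpha$ increase strictly, so $\operatorname{dens}X=\lambda^+$. The definitions give the following fact, which also holds within any initial segment of limit length.

**(T)** Given finitely many tails and finitely many vectors of $E_\infty$, some tail is contained in those tails and disjoint from those vectors.

Fix $\alpha$, and let $J,\pi$ belong to the step from $p_\alpha$. By (3) and (4), each $x\in E_\infty$ is uniquely of the form $e+Jc$ with $e\in E_\alpha$. Put $\Phi_\alpha x=c$, and let $U_\alpha^mx$ be the part of the sum $Jc$ indexed by $\bigcup_{n\ge m}I_n$. Then
$$x-U_\alpha^mx\in E_\alpha,\qquad U_\alpha^mx\in E_\infty\cap V_\alpha^m,\qquad\|U_\alpha^mx\|=\|\Phi_\alpha x\|=\operatorname{dist}(x,X_\alpha).\tag{5}$$

Both maps extend continuously to $X$. The space $W_\alpha=\Phi_\alpha X$ is isometric to $X/X_\alpha$, hence closed. It satisfies $Q_\alpha\subseteq W_\alpha\subseteq Q_\alpha\oplus_\infty\ell_\infty(I')$. Consequently
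$$W_\alpha=Q_\alpha\oplus_\infty\big(W_\alpha\cap\ell_\infty(I')\big).\tag{6}$$

### Equivalent norms

For an equivalent norm $N$ on $X$ and a tail $T$ of the tower, put
$$b(T)=\sup\{N(v):v\in E_\infty\cap T,\ \|v\|=1\}.$$
Call $N$ *normalized* if $\inf_Tb(T)=1$. Every equivalent norm has a normalized multiple. Countably many tails suffice to compute the infimum, so for normalized $N$,
$$\lim_m b(V_\alpha^m)=1\quad\text{for all sufficiently large }\alpha.\tag{7}$$

**Lemma 2.** *Suppose $b(T)\le1+\varepsilon$, and let $u,u'\in E_\infty\cap T$ be disjoint unit vectors. Let $f,f'$ be linear functionals with $|f|,|f'|\le N$ and $f(u),f'(u')\ge1-\varepsilon$. Then for every $e\in X$,*
$$N(u-u'+e)\ge1-3\varepsilon-\tfrac12|f(e)-f'(e)|.$$

*Proof.* Since $N(u\pm u')\le1+\varepsilon$, we have $|f(u')|,|f'(u)|\le2\varepsilon$. Apply $(f-f')/2$ to $u-u'+e$. ∎

A frame is *good* for a norm $N$ on its space $E$ if
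$$\limsup_{n}\ \inf_{i\in I_n}N(y_i+e)\ge1\qquad\text{for every }e\in E.$$

### The guessing rule

Enumerate $\ell_\infty(\Gamma)=\{z_\xi:\xi<\lambda^+\}$. In both constructions we will have a set $S$ of limit ordinals and functions $g_\delta:\delta\to\mathbb R^2$ such that
$$\{\delta\in S:g_\delta=g|_\delta\}\text{ is stationary for every }g:\lambda^+\to\mathbb R^2.\tag{8}$$
At each $\delta\in S$, the construction will specify a nonempty class of *admissible* frames. All of them have space $E_\delta=\bigcup_{\alpha<\delta}E_\alpha$ and extend the earlier frames. We then proceed as follows.

1. If possible, choose equivalent norms $N_1^\delta,N_2^\delta$ on $X_\delta$ with $(N_1^\delta(z_\xi),N_2^\delta(z_\xi))=g_\delta(\xi)$ whenever $\xi<\delta$ and $z_\xi\in E_\delta$. Otherwise let both be $\|\cdot\|$.
2. Choose an admissible frame $p_\delta$, good for $N_1^\delta$ if there is one.
3. Let $Q_\delta$ be an isometric copy of $c_0\big((X_\delta,N_1^\delta)\oplus_\infty(X_\delta,N_2^\delta)\big)$.

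For $\alpha\notin S$ take $Q_\alpha=\{0\}$.

Put $R_\delta=\{z_\xi:\xi<\delta\}\cap\bigcup_{\alpha<\delta}E_\alpha$. These sets have size at most $\lambda$ and increase continuously to $E_\infty$. For $\delta$ in a club (closed unbounded set), $R_\delta$ is dense in $\bigcup_{\alpha<\delta}E_\alpha$.

**Proposition 3.** *Suppose a tower follows this rule and satisfies:*

**(∗)** *For every normalized $N$ there is a club such that, at each $\delta\in S$ in that club, some admissible frame is good for $N$.*

*Then $D(X)\le9$.*

*Proof.* Given equivalent norms $N_1,N_2$, apply (8) to a function with $g(\xi)=(N_1(z_\xi),N_2(z_\xi))$ for $z_\xi\in E_\infty$. By the density of $R_\delta$,
$$N_1^\delta=N_1|_{X_\delta}\text{ and }N_2^\delta=N_2|_{X_\delta}\quad\text{for stationarily many }\delta\in S.\tag{9}$$

*Step 1. If $N$ is normalized, then for all sufficiently large $\alpha$,*
$$N(x)\ge\|\Phi_\alpha x\|\qquad(x\in X).\tag{10}$$

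By (∗) and (9), there is $\delta$ satisfying (7) such that $p_\delta$ is good for $N$. Let $x\in E_\infty$, and suppose $c=\Phi_\delta x$ has norm $1$. Given $\varepsilon>0$, choose $m$ with $b(V_\delta^m)\le1+\varepsilon$. Write $x=e+v$ with $v=U_\delta^mx$ and $e\in E_\delta$.

Fix $j$ with $c_j\ne0$. For every large $n\ge m$ there is $i\in I_n$ with $\pi(i)=j$. The vector $v'=2c_jy_i-v$ is obtained from $v$ by changing the signs of all coefficients but one. So it is a unit vector in $E_\infty\cap V_\delta^m$. Since $x+v'=e+2c_jy_i$,
$$N(x)\ge2|c_j|\,N\Big(y_i+\frac e{2c_j}\Big)-(1+\varepsilon).$$
Goodness gives $N(x)\ge2|c_j|-1-\varepsilon$. Taking the supremum over $j$ and letting $\varepsilon\to0$ gives $N(x)\ge1$.

By homogeneity and density, $N(x)\ge\operatorname{dist}(x,X_\delta)$ on $X$. This implies (10) for all $\alpha\ge\delta$.

*Step 2. Absorption.* Let $N_1,N_2$ be equivalent norms. Scaling does not change isometry classes, so assume both are normalized. Choose $\alpha$ as in (9), so large that (7) and (10) hold for both norms.

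By the choice of $Q_\alpha$, the space $(X_\alpha,N_t)\oplus_\infty Q_\alpha$ is isometric to $Q_\alpha$ for $t=1,2$. By (6), $(X_\alpha,N_t)\oplus_\infty W_\alpha$ is therefore isometric to $W_\alpha$.

Fix $t$ and $\varepsilon>0$. By (5) and (7), for large $m$ the map $U=U_\alpha^m$ satisfies $N_t(Ux)\le(1+\varepsilon)\|\Phi_\alpha x\|$ on $X$. Define
$$\Psi:(X,N_t)\to(X_\alpha,N_t)\oplus_\infty W_\alpha,\qquad\Psi x=\big(\tfrac12(x-Ux),\ \Phi_\alpha x\big).$$
This map is onto, since $\Psi(2y+Ux)=(y,\Phi_\alpha x)$ for $y\in X_\alpha$. By (10) and the bound on $U$,
$$\|\Psi x\|\le(1+\varepsilon/2)N_t(x),\qquad N_t(x)\le N_t(x-Ux)+N_t(Ux)\le(3+\varepsilon)\|\Psi x\|.$$
Hence $d((X,N_t),W_\alpha)\le3$ for both values of $t$, and the two renormings are at distance at most $9$. ∎

## 4. Proof of Theorem B under $\diamondsuit$

Let $\Gamma=\mathbb N$, and let $S$ be the set of countable limit ordinals. Then (8) is a standard form of $\diamondsuit$. We use frames in which $E$ has countable dimension and $|I_n|=n$. Start with $E_0=c_{00}$ and the unit vector basis.

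**Successor stages.** Take $\Lambda$ countably infinite and $|I_n'|=n$. Enumerate $\Lambda\cup I'=\{j_1,j_2,\dots\}$ so that $j_t\in\Lambda\cup I_1'\cup\dots\cup I'_t$. Let $\pi$ map $I_n$ onto $\{j_1,\dots,j_n\}$. The separable space $Q_\alpha$ embeds isometrically in $\ell_\infty(\Lambda)$, and we take $Q^0$ of countable dimension.

**Limit stages.** At $\delta$, call a frame of the above kind admissible if its space is $E_\delta=\bigcup_{\alpha<\delta}E_\alpha$ and it extends all earlier frames.

**Lemma 4.** *Let $M_1,M_2,\dots$ be sets of unit vectors of $E_\delta$, each meeting every tail $V_\alpha^m$ with $\alpha<\delta$. Then there is an admissible frame with $y_i\in M_n$ for $i\in I_n$.*

*Proof.* Enumerate $\delta=\{\gamma_1,\gamma_2,\dots\}$ and a spanning set $\{e_1,e_2,\dots\}$ of $E_\delta$. Using (T), choose the vectors one at a time. For $i\in I_n$ take
$$y_i\in M_n\cap V_{\gamma_1}^n\cap\dots\cap V_{\gamma_n}^n,$$
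disjoint from $e_1,\dots,e_n$ and from all previously chosen vectors. This gives a frame with $V^n\subseteq V_{\gamma_t}^n$ for $n\ge t$. The inclusions $E_\delta\subseteq E_\alpha+V_\alpha$ hold by induction. ∎

Taking each $M_n$ to be the whole unit sphere of $E_\delta$ shows that admissible frames exist. So the guessing rule produces a tower.

**Verification of (∗).** Let $N$ be normalized. We claim that for every tail $T$, finite $F\subseteq E_\infty$ and $\varepsilon>0$, there is a unit vector $w\in E_\infty\cap T$ with
$$N(w+e)\ge1-4\varepsilon\qquad(e\in F).$$

Shrink $T$ so that $b(T)\le1+\varepsilon$. Every tail has $b\ge1$, so (T) gives an infinite disjoint sequence of unit vectors $u_k\in E_\infty\cap T$ with $N(u_k)>1-\varepsilon$. Choose functionals $|f_k|\le N$ with $f_k(u_k)=N(u_k)$. For some $j\ne k$ we have $|f_j(e)-f_k(e)|\le2\varepsilon$ for all $e\in F$. By Lemma 2, $w=u_j-u_k$ proves the claim.

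By closing off, there is a club of limit $\delta$ with two properties. First, $R_\delta$ is dense in $E_\delta$. Second, the claim has a witness in $E_\delta$ whenever $T$ is a tail from a stage below $\delta$, $F\subseteq R_\delta$ is finite, and $\varepsilon$ is rational.

For such $\delta$, enumerate $R_\delta=\{r_1,r_2,\dots\}$ and apply Lemma 4 to
$$M_n=\{w\in E_\delta:\|w\|=1,\ N(w+r_l)\ge1-1/n\text{ for }l\le n\}.$$
By the density of $R_\delta$, the resulting frame is good for $N$. Proposition 3 now proves Theorem B in case 1. ∎

## 5. Proof of Theorem B for singular $\lambda$

### The combinatorial principle

Write $\operatorname{acc}C$ for the set of limit points of $C$ below $\sup C$. For singular $\lambda$, the hypotheses $\square_\lambda$ and $2^\lambda=\lambda^+$ imply Gray's *square with built-in diamond* (Rinot [R]; see also [ASS]). That is, there are $(C_\beta,A_\beta)$, for limit $\beta<\lambda^+$, such that:

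- $C_\beta$ is a club in $\beta$ of order type at most $\lambda$, and $A_\beta\subseteq\beta$;
- if $\gamma\in\operatorname{acc}C_\beta$, then $C_\gamma=C_\beta\cap\gamma$ and $A_\gamma=A_\beta\cap\gamma$;
- for every $A\subseteq\lambda^+$ and club $G\subseteq\lambda^+$, some $\beta$ satisfies $\operatorname{otp}C_\beta=\lambda$, $A_\beta=A\cap\beta$ and $\operatorname{acc}C_\beta\subseteq G$.

Code functions by subsets of $\lambda^+$, and pass to an accumulation point in the last clause. This gives functions $g_\beta:\beta\to\mathbb R^2$ and $h_\beta:\beta\to\ell_\infty(\Gamma)$ with the following property.

**(SD)** For all $g:\lambda^+\to\mathbb R^2$ and $h:\lambda^+\to\ell_\infty(\Gamma)$, every club $G$, and every infinite regular $\theta<\lambda$, there is $\beta$ with $\operatorname{otp}C_\beta=\theta$ such that each $\alpha\in\operatorname{acc}C_\beta\cup\{\beta\}$ lies in $G$ and has $g_\alpha=g|_\alpha$ and $h_\alpha=h|_\alpha$.

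In particular, (8) holds for $S=\{\delta:\operatorname{otp}C_\delta=\omega\}$.

### Anchored frames

Choose uncountable regular cardinals $\kappa_n\uparrow\lambda$ with $2^{\kappa_n}<\kappa_{n+1}$. Let $B_n=\{0,1\}^{\kappa_n}$ and $\Gamma=\bigsqcup_nB_n$.

A *cone* in $B_n$ is the set of all extensions of a fixed $0$–$1$ sequence of length less than $\kappa_n$. It has size $2^{\kappa_n}$ and splits into two cones, its *left* and *right halves*. A decreasing chain of fewer than $\kappa_n$ cones intersects in a cone.

An *anchored frame* is a frame in which $I_n$ is a cone in $B_n$ and $y_i(i)=1$, together with subspaces $H^1\subseteq H^2\subseteq\cdots$. We require that $H^n$ be the weak\* closed span of fewer than $\kappa_n$ vectors, and that
$$E\subseteq\bigcup_nH^n,\qquad Y^n\subseteq H^{n+1},\qquad H^n\perp V^n.$$
Elements of $H^n$ are constant on any set on which all its generators are constant. Hence $|H^n|\le2^{2^{\kappa_n}}<\lambda$ and $|E|\le\lambda$. We call $(I_n,(y_i)_{i\in I_n},H^n)$ the *$n$-th level* of the frame.

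Write $q\le_kp$ if $E_p\subseteq E_q\subseteq E_p+V_p$ and
$$I_n^q\subseteq I_n^p,\qquad V_q^n\subseteq V_p^n,\qquad H_q^n\supseteq H_p^n\qquad(n\ge k).$$
This relation is transitive and implies extension. We use four operations.

**(I) Steps.** Let $p$ be anchored and $\operatorname{dens}Q\le\lambda$. Let $L_n$ be the left half of $I_n$, and $I_n'$ the left half of $L_n$. Take a new set $\Lambda=\bigcup\Lambda_n$, an increasing union with $|\Lambda_n|=\kappa_n$.

Define $\pi$ on $\bigcup L_n$ to be the identity on $I'$ and to map $L_n\setminus I'_n$ onto $\Lambda_n\cup I_1'\cup\dots\cup I_n'$. Embed $Q$ isometrically in $\ell_\infty(\Lambda)$. Take a dense subspace $Q^0=\bigcup_{n\ge1}Q^n$, an increasing union with $\dim Q^n<\kappa_n$.

Form the $Q$-step $p'$. Let $H'^{\,n}$ be the weak\* closed span of $H^n$, $JQ^n$, and the $y'_j$ with $j\in\bigcup_{l<n}I'_l$. These vectors are disjoint from $V'^{\,n}$, and fewer than $\kappa_n$ generators suffice. So $p'$ is anchored, $p'\le_1p$, and
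$$V_{p'}\perp y_i^p\quad\text{whenever $i$ lies in the right half of some }I_n^p.\tag{11}$$

**(II) Splicing.** Suppose $q\le_rp$. Keep $E_q$ and the levels $n\ge r$ of $q$. For $n<r$, use the $n$-th level of $p$ with $I_n$ cut down to its right half. Since $V_q^r\subseteq V_p^r$ and $H_p^r\subseteq H_q^r$, the result $q^*$ is an anchored frame. It satisfies $q^*\le_rq$ and $q^*\le_1p$. If $p'$ is a step from $p$ as in (I), then (11) gives
$$u\perp V_{q^*}\quad\text{for every }u\in V_{p'}\cap H_q^r.\tag{12}$$

**(III) Countable limits.** Suppose $\alpha_j\uparrow\delta$, $1=n_1<n_2<\cdots$, and $p_{\alpha_{j+1}}\le_{n_{j+1}}p_{\alpha_j}$. Put $E=\bigcup_jE_{\alpha_j}$. For $n_j\le n<n_{j+1}$, use the $n$-th level of $p_{\alpha_j}$ with $I_n$ cut down to its right half.

For $n\ge n_j$, the chosen vectors of level $n$ lie in $V_{\alpha_j}^n$, and $H^n\supseteq H^n_{\alpha_j}$. It follows that we obtain an anchored frame $q$ with $q\le_{n_j}p_{\alpha_j}$ for all $j$.

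We also need a *decorated* version. Suppose that for each $j$ we have disjoint unit vectors $w_i\in V_{\alpha_j+1}^{n_j}$, $i\in I_{n_j}$, all of whose bounded sums lie in $E\cap H_{\alpha_{j+1}}^{n_{j+1}}$. Here $p_{\alpha_j+1}$ is a step from $p_{\alpha_j}$ as in (I). Replace $y_i$ by $y_i+w_i$ for $i\in I_{n_j}$, and add these $w_i$ to the generators of $H^n$ for $n_j<n<n_{j+1}$.

The $w_i$ lie in $V_{\alpha_j}^{n_j}$. By (11) they are disjoint from the original vectors of the levels $n_j\le n<n_{j+1}$. They are also disjoint from $V_{\alpha_{j+1}}^{n_{j+1}}$, which contains the vectors of all later levels. There are only $2^{\kappa_{n_j}}<\kappa_{n_j+1}$ of them. So the result is still an anchored frame, and is still $\le_{n_j}p_{\alpha_j}$ for every $j$.

**(IV) Chain limits.** Let $A$ be a nonempty set of ordinals with no maximum and $|A|<\kappa_k$. Suppose $p_{\gamma'}\le_kp_\gamma$ for $\gamma<\gamma'$ in $A$. For $n\ge k$ put
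$$I_n=\bigcap_{\gamma\in A} I_n^\gamma,\qquad y_i=\lim_{\gamma\in A} y_i^\gamma,\qquad H^n=\overline{\operatorname{span}}^{\,w^*}\bigcup_{\gamma\in A} H_\gamma^n.$$

To see that the limit exists, let $\gamma<\gamma'$. Since $y_i^{\gamma'}\in V_\gamma^n$ and $y_i^{\gamma'}(i)=1$, the vector $y_i^{\gamma'}$ agrees with $y_i^\gamma$ on the support of $y_i^\gamma$. So the pointwise limits exist and are disjoint unit vectors with $y_i(i)=1$. Weak\* closedness gives $Y^n\subseteq H^{n+1}$ and $V^n\subseteq V_\gamma^n$ for all $\gamma\in A$. Hence $H^n\perp V^n$.

For $n<k$ use the levels of $p_{\min A}$. Finally put
$$E=\Big(\bigcup_nH^n\Big)\cap\bigcap_{\gamma\in A}(E_\gamma+V_\gamma).\tag{13}$$
This space contains every $E_\gamma$ and every $Y^n$. We obtain an anchored frame that is $\le_kp_\gamma$ for all $\gamma\in A$.

### The tower

We maintain two conditions.

- **(H1)** If $\alpha<\beta$, then $p_\beta\le_kp_\alpha$ for some $k$.
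- **(H2)** If $\operatorname{otp}C_\beta<\kappa_k$ and $\gamma\in\operatorname{acc}C_\beta$, then $p_\beta\le_kp_\gamma$.

Start with $I_n=B_n$, $y_i=\mathbf 1_{\{i\}}$, $H^n=\ell_\infty(\bigcup_{l<n}B_l)$ and $E=\bigcup H^n$. At successor stages use (I). At a limit $\beta$ there are four cases.

1. **$\beta\in S$.** The admissible frames are the anchored frames with space $\bigcup_{\alpha<\beta}E_\alpha$ that satisfy (H1). They exist by (III). Follow the guessing rule.
2. **$\operatorname{acc}C_\beta$ has a maximum $\gamma$.** Then $\operatorname{cf}\beta=\omega$. Take $q$ from (III). Choose $r$ so large that $q\le_rp_\gamma$ and, if $h_\beta(\gamma)\in E_q$, also $h_\beta(\gamma)\in H_q^r$. Let $p_\beta$ be the splice (II) of $q$ and $p_\gamma$.
3. **$\operatorname{acc}C_\beta$ is unbounded in $\beta$ and $\operatorname{otp}C_\beta<\lambda$.** Apply (IV) to $A=\operatorname{acc}C_\beta$ and the least $k$ with $\operatorname{otp}C_\beta<\kappa_k$. Its hypothesis follows from the coherence of the $C_\gamma$ and from (H2).
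4. **$\operatorname{otp}C_\beta=\lambda$.** Then $\operatorname{cf}\beta=\omega$. Use (III).

Condition (H1) is preserved by transitivity. Condition (H2) is vacuous in cases 1 and 4 and holds by construction in case 3. In case 2 it follows from $p_\beta\le_1p_\gamma$ and (H2) at $\gamma$.

**Lemma 5.** *Let $M\subseteq E_\infty$ be a set of unit vectors meeting every tail, and let $\theta<\lambda$ be regular and uncountable. Then $M$ contains $\theta$ pairwise disjoint vectors all of whose bounded sums lie in a single set $E_\beta\cap H_\beta^r$.*

*Proof.* Fix $k$ with $\theta<\kappa_k$. For each $\gamma<\lambda^+$ choose $u_\gamma\in M\cap V_{\gamma+1}^k$. Apply (SD) to $h(\gamma)=u_\gamma$ and to the club of those $\alpha$ for which $u_\gamma\in\bigcup_{\xi<\alpha}E_\xi$ for all $\gamma<\alpha$. We obtain $\beta$ with $\operatorname{otp}C_\beta=\theta$. Put $A=\operatorname{acc}C_\beta$. By (H2), the frames indexed by $A\cup\{\beta\}$ form a $\le_k$-decreasing chain.

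For $\gamma\in A$, let $\gamma^*$ be the next element of $A$. Stage $\gamma^*$ falls under case 2, with $h_{\gamma^*}(\gamma)=u_\gamma\in E_{\gamma^*}$. By (12), $u_\gamma\perp V_{\gamma^*}$. For $\eta>\gamma$ in $A$ we have $u_\eta\in V_\eta^k\subseteq V_{\gamma^*}$. So the vectors $u_\gamma$, $\gamma\in A$, are pairwise disjoint.

Choose $r\ge k$ and $A'\subseteq A$ of size $\theta$ with $u_\gamma\in H_{\gamma^*}^r$ for all $\gamma\in A'$. Given bounded scalars $(a_\gamma)$, put
$$s_\alpha=\sum_{\gamma\in A'\cap\alpha}a_\gamma u_\gamma\qquad(\alpha\in A\cup\{\beta\}).$$
Then $s_\alpha\in H_\alpha^r$ by weak\* closedness.

We show by induction that $s_\alpha\in E_\alpha$. The first sum is zero, and the step from $\gamma$ to $\gamma^*$ uses only $u_\gamma\in E_{\gamma^*}$. A limit point $\alpha$ of $A$, including $\alpha=\beta$, falls under case 3. For every $\gamma\in A\cap\alpha$,
$$s_\alpha=s_\gamma+(s_\alpha-s_\gamma)\in E_\gamma+V_\gamma.$$
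So $s_\alpha\in E_\alpha$ by (13). Taking $\alpha=\beta$ finishes the proof. ∎

### Verification of (∗)

Let $N$ be normalized.

**Claim.** *For all $\alpha<\lambda^+$ and $n\ge1$ there are $2^{\kappa_n}$ disjoint unit vectors $w\in V_{\alpha+1}^n$, with all bounded sums in a single set $E_\beta\cap H_\beta^r$, such that*
$$N(w+e)\ge1-1/n\qquad\text{for all }e\in F:=E_\infty\cap H_\alpha^{n+1}.\tag{14}$$

Let $\varepsilon=1/(3n)$, and take a tail $T\subseteq V_{\alpha+1}^n$ with $b(T)\le1+\varepsilon$. By (T), the set
$$M=\{u\in E_\infty\cap T:\|u\|=1,\ N(u)>1-\varepsilon\}$$
meets every tail. Since $|F|<\lambda$, there is a regular $\theta<\lambda$ larger than both $|\mathbb R^F|$ and $2^{\kappa_n}$.

Take $\theta$ vectors $u$ from Lemma 5, with functionals $|f_u|\le N$ such that $f_u(u)=N(u)$. Some $\theta$ of these functionals have the same restriction to $F$. Group the corresponding vectors into pairs and take differences. Lemma 2 gives (14), which proves the claim.

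Write $\beta(\alpha,n)$ and $r(\alpha,n)$ for the parameters in the claim. Let $\delta\in S$ lie in the club of ordinals closed under $(\alpha,n)\mapsto\beta(\alpha,n)$. Using (H1), choose recursively $\alpha_j\uparrow\delta$ and $1=n_1<n_2<\cdots$ such that

- $\alpha_{j+1}>\beta(\alpha_j,n_j)$ and $n_{j+1}\ge r(\alpha_j,n_j)$;
- $p_{\alpha_{j+1}}\le_{n_{j+1}}p_{\alpha_j}$ and $p_{\alpha_{j+1}}\le_{n_{j+1}}p_{\beta(\alpha_j,n_j)}$.

The vectors given by the claim for $(\alpha_j,n_j)$ then meet the requirements of the decorated version of (III). This yields an admissible frame at $\delta$.

Let $e\in E_\delta$. For all large $j$ we have $e\in H_{\alpha_j}^{n_j}$, so $y_i^{\alpha_j}+e\in E_\infty\cap H_{\alpha_j}^{n_j+1}$ for every $i\in I_{n_j}$. By (14),
$$\inf_{i\in I_{n_j}}N\big(y_i^{\alpha_j}+w_i+e\big)\ge1-1/n_j.$$
Thus the frame is good for $N$. This proves (∗), and Proposition 3 completes the proof of Theorem B. ∎
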